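\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\numberwithin{equation}{section}

\begin{document}
\title[Subquadratic harmonic functions]{\bf Harmonic functions of subquadratic growth on positively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked whether the space of harmonic functions of growth order at most $d$ on a nonnegatively curved manifold is never larger than on Euclidean space. We show that for real $d$ the answer is negative even under positive sectional curvature. For every $n\ge5$ we construct a complete strictly convex hypersurface $M^n\subset\R^{n+1}$ and a number $d<2$ for which this space has dimension at least $\binom{n-1}{2}+1$. The Euclidean value is $n+1$. The metric cone at infinity of $M$ is unique, but its limit measure varies periodically with the logarithm of the scale.
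\end{abstract}

\maketitle

\section{Introduction}

For a complete Riemannian manifold $M^n$ and a real number $d\ge0$, let $h_d(M)$ be the dimension of the space of harmonic functions with $|u|\le C(1+r)^d$, where $r$ is the distance to a fixed point. Li and Wang \cite{LW} obtained the following estimate, whose right hand side is the value for $\R^n$.

\begin{theorem}\label{lw}
If $M^n$ is complete and has nonnegative sectional curvature, then
$$
\liminf_{d\to\infty}d^{1-n}h_d(M)\le\frac{2}{(n-1)!}.
$$
\end{theorem}

The subject goes back to Yau, who conjectured that $h_d(M)$ is finite when the Ricci curvature is nonnegative, and asked whether
\begin{equation}\label{yau}
h_d(M^n)\le h_d(\R^n).
\end{equation}
Finiteness was proved by Colding and Minicozzi \cite{CM1}, and the bound $C(n)d^{n-1}$ for $d\ge1$ in \cite{CM2} and \cite{Li}. Li and Tam established (\ref{yau}) for $d=1$ \cite{LT1} and for surfaces \cite{LT2}. On the other hand, Donnelly \cite{Do} found manifolds of nonnegative Ricci curvature, of dimension $n\ge5$, on which (\ref{yau}) fails for some $d\in(1,2)$.

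Under nonnegative sectional curvature there has been more reason to expect (\ref{yau}). Besides Theorem \ref{lw}, its analogue for holomorphic functions holds for all real $d$ on K\"ahler manifolds of nonnegative bisectional curvature \cite{N}, \cite{CFYZ}, and even of nonnegative holomorphic sectional curvature \cite{Liu}. Recently Lin, Wang and Xu \cite{LWX} proved the underlying eigenvalue comparison for two-spheres of curvature at least one, which occur as the cross sections at infinity in dimension three. The purpose of this paper is to show that (\ref{yau}) nevertheless fails, even under positivity of the curvature operator.

\begin{theorem}\label{main}
For every $n\ge5$ there are a number $d\in(1,2)$ and a smooth complete noncompact hypersurface $M^n\subset\R^{n+1}$, with positive definite second fundamental form, such that
$$
h_d(M)\ge\binom{n-1}{2}+1>n+1=h_d(\R^n).
$$
\end{theorem}

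Let us explain why sectional curvature calls for a different construction. Growth orders of harmonic functions are usually read off from the spectrum of a tangent cone at infinity; see \cite{Di}, \cite{X} and \cite{H}. Under a Ricci lower bound one can look for a cross section with too many small eigenvalues, as in \cite{Do} and \cite{A}. One can also let the cone change with the scale, so that growth orders become averages. We do not know a cross section of the first kind with sectional curvature at least one, and under nonnegative sectional curvature the metric cone at infinity is unique. However, a collapsed limit also carries a measure, which need not be determined by the metric \cite{CC}. It is this measure that we vary.

The proof has three stages. We start from the cone $\{x,y\ge0\}\times\R^{n-3}$ with the weight $(xy)^{1/4}$. It has exactly $\binom{n-1}{2}+1$ independent harmonic polynomials of degree at most two. When the weight is perturbed slightly and slowly, the quadratic part of a harmonic function obeys a linear system of ordinary differential equations in the logarithm of the scale. One admissible perturbation, which imitates a widening of the quadrant, lowers the growth of the single function $x^2-y^2$. Others couple this function to the remaining quadratics. In Section 2 we combine them into a periodic cycle which moves each quadratic in turn into the position of $x^2-y^2$ and damps it there. Stabilization by periodic coefficients is a familiar idea in control theory (cf.\ \cite{B}), and the case needed here is elementary.

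In Section 3 the cycle is realized by one concave function $f$ on one convex cone. In Section 4 we rotate the graph of $f$ and smooth the resulting convex set by the heat flow of its distance function. This gives $M$. The harmonic functions are produced by the three circle argument of Ding \cite{Di} and Xu \cite{X}, which we carry out directly on $M$.

By taking products we obtain a failure below every larger integer as well.

\begin{corollary}\label{cor}
For every integer $\ell\ge2$ and every sufficiently large $n$, there is a complete $n$-manifold with nonnegative curvature operator on which (\ref{yau}) fails for some $d\in(\ell-1,\ell)$.
\end{corollary}

Our degrees are not integers and our manifolds do not have maximal volume growth. For nonnegative sectional curvature, this paper does not decide (\ref{yau}) under either of those two additional restrictions.

\section{A periodic linear system}

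Let $k=n-3\ge2$ and $m=k+2$. Write $X=(x,y,z)\in\R\times\R\times\R^k=\R^m$ and $B_r=\{|X|<r\}$. Let $K\subset\R^m$ be a closed convex cone with nonempty interior and let $w\ge0$ be a weight on $K$. A function $v$ on $K\cap B_\rho$, Lipschitz on each smaller ball, is called \emph{$w$-harmonic} if
\begin{equation}\label{weak}
\int_K\langle\nabla v,\nabla\varphi\rangle\,w\,dX=0\qquad\text{for all }\varphi\in C_c^\infty(B_\rho).
\end{equation}
The test functions need not vanish on $\partial K$. Our model is
$$
K_0=\{x\ge0,\ y\ge0\},\qquad w_0=(xy)^{1/4},\qquad L=\Delta+\frac1{4x}\partial_x+\frac1{4y}\partial_y .
$$
Put $D=m+\frac12$. Let $\cP_j$ be the space of homogeneous polynomials of degree $j$ which are even in $x$, even in $y$, and annihilated by $L$. For $P\in\cP_j$ and a function $\chi$ of $r=|X|$,
\begin{equation}\label{radial}
L(P\chi)=P\Bigl(\chi''+\frac{2j+D-1}{r}\chi'\Bigr).
\end{equation}
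Since $w_0$ vanishes on $\partial K_0$, integration by parts against $w_0$ gives no boundary terms there. The next lemma is standard (cf.\ \cite{DX}).

\begin{lemma}\label{expand}
A $w_0$-harmonic function on $K_0\cap B_\rho$ has an expansion $v=\sum_{j\ge0}v_j$, with $v_j\in\cP_j$, which is orthogonal in $L^2(w_0)$ on each sphere. In particular, the $w_0$-average of $v^2$ over $K_0\cap B_r$ has the form $\sum a_jr^{2j}$ with $a_j\ge0$.
\end{lemma}

\begin{proof}
By (\ref{radial}) and induction on the degree, every polynomial even in $x$ and $y$ is a sum of terms $|X|^{2i}P$ with $P\in\cP_j$. By the Stone--Weierstrass theorem the spaces $\cP_j$ therefore span a dense subspace of $L^2(K_0\cap\partial B_1,w_0)$. They are orthogonal by Green's formula. For $P\in\cP_j$, let $g(r)$ be the inner product of $v(r\,\cdot)$ with $P$ on the unit sphere. Testing (\ref{weak}) with $P\chi$ gives $g=c_1r^j+c_2r^{2-j-D}$, and $c_2=0$ because $v$ is bounded near the origin.
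\end{proof}

Let $N=k(k+1)/2$ and $Q_1=|z|^2$. Let $Q_2,\dots,Q_N$ be a basis of the traceless quadratic forms in $z$ which is orthogonal on the unit sphere of $\R^k$. Then
$$
P_0=x^2-y^2,\qquad P_1=|z|^2-\frac{2k}5(x^2+y^2),\qquad P_j=Q_j\quad(2\le j\le N)
$$
is an orthogonal basis of $\cP_2$. The space $\cP_1$ consists of the linear functions of $z$, so
\begin{equation}\label{count}
\dim(\cP_0\oplus\cP_1\oplus\cP_2)=1+k+(N+1)=\binom{n-1}2+1 .
\end{equation}

We now describe the perturbations. For $b\in\R$ and $q\in\R^N$ set $Q=\sum q_jQ_j$ and
\begin{equation}\label{controls}
\alpha=by+|z|+\frac{Q(z)}{|z|},\qquad\beta=bx+|z|-\frac{Q(z)}{|z|},\qquad
w_1=-\frac{w_0}4\Bigl(\frac\alpha x+\frac\beta y\Bigr).
\end{equation}
The function $w_1$ is locally integrable on $K_0$. On the unit sphere of $\R^k$, the Hessian of $|z|\pm Q/|z|$ annihilates $z$ and equals $I+O(|q|)$ on $z^\perp$. Hence we may fix $\epsilon_0>0$ such that $\alpha$ and $\beta$ are convex whenever $|q|\le\epsilon_0$. There is no restriction on $b$.

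Fix a nonzero $\kappa\in C_c^\infty(0,1)$ with $\kappa\ge0$, and let $\chi(r)=\int_r^\infty s\kappa(s)\,ds$. Define an inner product on $\cP_2$, with norm $|\cdot|$, and an operator $\mathcal B=\mathcal B(b,q)$ on $\cP_2$ by
\begin{equation}\label{defB}
(U,P)=\int_{K_0}UP\,\kappa\,w_0\,dX,\qquad
(\mathcal BU,P)=\int_{K_0}\langle\nabla U,\nabla(P\chi)\rangle\,w_1\,dX .
\end{equation}
Let $e_j=P_j/|P_j|$. For $j\ge1$ let $\sigma_j$ be the operator which interchanges $e_0$ and $e_j$ and annihilates the other $e_i$.

\begin{lemma}\label{matrix}
There are real numbers $\lambda_0,\dots,\lambda_N$ and nonzero real numbers $\gamma_0,\dots,\gamma_N$ such that, in the basis $e_0,\dots,e_N$,
$$
\mathcal B(b,q)=\operatorname{diag}(\lambda_0+\gamma_0b,\lambda_1,\dots,\lambda_N)+\sum_{j=1}^N\gamma_jq_j\sigma_j .
$$
\end{lemma}

\begin{proof}
We have $\chi'=-r\kappa$ and $\int r^{D+1}\chi\,dr=(D+2)^{-1}\int r^{D+3}\kappa\,dr$. Thus, in polar coordinates, each integral in (\ref{defB}) is $\int r^{D+3}\kappa\,dr$ times a spherical integral independent of $\kappa$. We may therefore compute $\mathcal B$ with $\kappa=\chi=e^{-r^2/2}$.

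Let $\E$ be expectation for the probability measure proportional to $w_0e^{-|X|^2/2}dX$ on $K_0$, and put $\Gamma(U,P)=\langle\nabla U,\nabla P\rangle-2UP$. Up to a fixed nonzero factor, $(\mathcal BU,P)$ equals
\begin{equation}\label{three}
\E\Bigl[\Bigl\{b\Bigl(\frac yx+\frac xy\Bigr)+|z|\Bigl(\frac1x+\frac1y\Bigr)+\frac{Q}{|z|}\Bigl(\frac1x-\frac1y\Bigr)\Bigr\}\Gamma(U,P)\Bigr].
\end{equation}
Integration by parts gives $\E\,\Gamma(U,P)=0$ for $U,P\in\cP_2$. Write $(x,y)=(s\cos\theta,s\sin\theta)$. The variables $s$, $\theta$, $|z|$ and $z/|z|$ are independent, and
$$
\E s^2=\tfrac52,\qquad\E s^4=\tfrac{45}4,\qquad\E s^3=\tfrac72\,\E s,\qquad\E|z|^3=(k+1)\,\E|z| .
$$
Under the interchange of $x$ and $y$, the polynomial $P_0$ is odd and $P_1,\dots,P_N$ are even. The first two terms in braces are even and the third is odd. So the first two do not couple $P_0$ to any $P_j$ with $j\ge1$, and the third has no other matrix entries.

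The first term is $b\,h(\theta)$ with $h=2/\sin2\theta$. For $i,j\ge1$ the function $\Gamma(P_i,P_j)$ is independent of $\theta$, so $\E[h\,\Gamma(P_i,P_j)]=0$. Next, $\Gamma(P_0,P_0)=4s^2-2s^4\cos^22\theta$ has mean zero. Consequently
$$
\E[h\,\Gamma(P_0,P_0)]=-\tfrac{45}2\operatorname{Cov}(h,\cos^22\theta)<0,
$$
since $h$ is a strictly increasing function of $\cos^22\theta$. Thus $\gamma_0\ne0$.

The second term is diagonal. Indeed, for distinct $i,j\ge1$ both $Q_iQ_j$ and $\langle\nabla Q_i,\nabla Q_j\rangle$ have mean zero on spheres in $\R^k$.

For the third term note that
$$
\Bigl(\frac1x-\frac1y\Bigr)P_0=-\frac{(x-y)^2(x+y)}{xy}=-s\,g(\theta),\qquad 0<\E g<\infty .
$$
Moreover $\Gamma(P_0,P_i)=-2P_0Q_i$ for $i\ge2$, and
$$
\Gamma(P_0,P_1)=-2P_0\Bigl(\frac{4k}5+|z|^2-\frac{2k}5s^2\Bigr).
$$
Take $Q=Q_j$. By spherical orthogonality, the entry between $P_0$ and $P_i$ vanishes unless $i=j$. For $i=j\ge2$ it is $2\,\E g\,\E s\,\E(Q_j^2/|z|)>0$. For $i=j=1$ it is
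$$
2\,\E g\,\E s\,\E|z|\,\Bigl(\frac{4k}5+k+1-\frac{7k}5\Bigr)>0 .
$$
Hence $\gamma_j\ne0$ for every $j$.
\end{proof}

\begin{proposition}\label{cycle}
For every $\eta>0$ there are $T>0$ and Lipschitz $T$-periodic functions $b(\tau)$ and $q(\tau)$, with $|q|\le\epsilon_0$, such that every solution of
$$
c'(\tau)=\mathcal B(b(\tau),q(\tau))\,c(\tau)
$$
satisfies $|c(T)|\le\eta|c(0)|$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the semigroup of solution operators given by piecewise constant $b$ and $q$ with $|q|\le\epsilon_0$. Fix $j\ge1$. Choose $b$ with $\lambda_0+\gamma_0b=\lambda_j$, take $q_j=\pm\epsilon_0$ and the other $q_i$ zero, and run the system for time $1/(\epsilon_0|\gamma_j|)$. On the plane spanned by $e_0,e_j$, this produces positive multiples of both $e^{\sigma_j}$ and $e^{-\sigma_j}$. With $q=0$ and a suitable $b$ we also obtain, on that plane, a positive multiple of $\operatorname{diag}(\coth^21,1)$. Each of these operators multiplies every other $e_i$ by a scalar. Since
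$$
\operatorname{diag}(\coth^21,1)\,e^{\sigma_j}e_j=(\coth1)\,e^{\sigma_j}e_0,
$$
their composition is an element $G_j\in\mathcal G$ with $G_je_j\in\R e_0$ and $G_je_i\in\R e_i$ for $i\ne0,j$.

Taking $q=0$ for time one and letting $\gamma_0b\to-\infty$, we see that the closure of $\mathcal G$ contains $J=\operatorname{diag}(0,e^{\lambda_1},\dots,e^{\lambda_N})$. The operator $JG_j$ maps the span of $e_j,\dots,e_N$ into the span of $e_{j+1},\dots,e_N$. Therefore
$$
(JG_N)\cdots(JG_1)J=0 ,
$$
and $\mathcal G$ contains an element of norm less than $\eta$. Let $T$ be its duration. Approximate its coefficients in $L^1(0,T)$ by Lipschitz periodic ones with $|q|\le\epsilon_0$. The solution operator depends continuously on the coefficients in $L^1$, which proves the claim.
\end{proof}

\section{A decay estimate on a weighted cone}

Write $\|\cdot\|$ for the supremum norm on $K_0\cap B_1$, and choose $C_1$ with $C_1^{-1}|P|\le\|P\|\le C_1|P|$ on $\cP_2$. Apply Proposition \ref{cycle} with $\eta=1/(32C_1^2)$. The period $T$ and the functions $b,q$ are now fixed. Denote the corresponding objects in (\ref{controls}) and (\ref{defB}) by $\alpha_\tau$, $\beta_\tau$, $w_{1,\tau}$ and $\mathcal B_\tau$. Choose $A$ such that $A|X|$ bounds $|\alpha_\tau(X)|$, $|\beta_\tau(X)|$ and their Lipschitz constants in $\tau$.

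For $0<\delta<1/(4A)$ put
$$
K=\{X:\ x\ge2A\delta|X|,\ y\ge2A\delta|X|\},\qquad\Lambda=e^{T/\delta}.
$$
This is a closed convex cone in $K_0$. It has nonempty interior and contains no line. On $K$ we have $\delta|\alpha_\tau|\le x/2$ and $\delta|\beta_\tau|\le y/2$. Thus
$$
F_\tau=\sqrt{(x-\delta\alpha_\tau)(y-\delta\beta_\tau)}
$$
is the geometric mean of two nonnegative concave functions, and so is concave. It is also homogeneous of degree one. Define on $K$
$$
f(X)=\inf_{s\in\R}\tfrac12\bigl(e^{s/2}+e^{-s/2}F_{\delta s}(X)\bigr).
$$
As an infimum of continuous concave functions, $f$ is concave and upper semicontinuous. Its rescalings are
\begin{equation}\label{ft}
f_t(X):=e^{-t/2}f(e^tX)=\inf_{s\in\R}\tfrac12\bigl(e^{s/2}+e^{-s/2}F_{\delta(t+s)}(X)\bigr).
\end{equation}
They have period $T/\delta=\log\Lambda$ in $t$. Since $\inf_s\frac12(e^{s/2}+e^{-s/2}F)=\sqrt F$ for a constant $F\ge0$,
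\begin{equation}\label{between}
\inf_\tau\sqrt{F_\tau}\le f_t\le\sup_\tau\sqrt{F_\tau}\le2|X|^{1/2}.
\end{equation}
We extend $f_t$ by zero to $K_0\setminus K$.

\begin{lemma}\label{weight}
For each $r>0$, as $\delta\to0$,
$$
\sup_{t\in\R}\int_{K_0\cap B_r}\bigl|f_t-w_0-\delta\,w_{1,\delta t}\bigr|\,dX=o(\delta).
$$
Also $f_t\to w_0$ uniformly in $t$ and on compact subsets of the interior of $K_0$.
\end{lemma}

\begin{proof}
On $K_0\cap B_r$ we have
\begin{equation}\label{dominate}
|f_t-w_0|\le C\delta\,w_0\Bigl(\frac1x+\frac1y\Bigr).
\end{equation}
On $K$ this follows from (\ref{between}), and off $K$ from $\min(x,y)<2A\delta r$. This proves the second assertion.

Fix an interior point $X$ of $K_0$. It lies in $K$ for small $\delta$. At $X$, the infimum in (\ref{ft}) can be restricted to a bounded range of $s$ independent of $t$ and $\delta$, and on that range $F_{\delta(t+s)}=F_{\delta t}+O(\delta^2)$. Hence
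$$
f_t(X)=\sqrt{F_{\delta t}(X)}+O(\delta^2)=w_0(X)+\delta\,w_{1,\delta t}(X)+O(\delta^2),
$$
uniformly in $t$. The function $w_0(1/x+1/y)$ is locally integrable, so the first assertion follows from (\ref{dominate}) by dominated convergence.
\end{proof}

The next result says that an $f$-harmonic function whose growth stays near quadratic loses a definite factor in each period.

\begin{proposition}\label{decay}
Given $C_0\ge1$, the following holds for all sufficiently small $\delta$. Let $v$ be $f$-harmonic on $K$, and suppose that $S(r)=\sup_{K\cap B_r}|v|$ is positive and satisfies
\begin{equation}\label{window}
C_0^{-1}\rho^{3/2}\le\frac{S(\rho r)}{S(r)}\le C_0\,\rho^{5/2},\qquad
\Lip(v|_{K\cap B_r})\le\frac{C_0S(r)}r
\end{equation}
for all $r>0$ and $\rho\ge1$. Then $S(\Lambda)\le\frac14\Lambda^2S(1)$.
\end{proposition}

\begin{proof}
Extend $v$ to $K_0$ by composing it with the nearest point projection onto $K$. This projection is $1$-Lipschitz and fixes the origin, so it changes neither $S$ nor the Lipschitz bounds. Put $v_t(X)=e^{-2t}v(e^tX)$. Then $v_t$ is $f_t$-harmonic on $K$ and $\|v_t\|=e^{-2t}S(e^t)$. Define $c(t)\in\cP_2$ by
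$$
(c(t),P)=\int_{K_0}v_tP\,\kappa\,w_0\,dX\qquad\text{for all }P\in\cP_2 .
$$

Consider any sequence $\delta_i\to0$, with arbitrary $v^i$ as in the statement and arbitrary $t_i$. By (\ref{window}), a subsequence of $v^i_{t_i}/\|v^i_{t_i}\|$ converges locally uniformly on $K_0$, with gradients converging weak-$*$ in $L^\infty_{\rm loc}$. The limit $U$ has $\|U\|=1$ and is $w_0$-harmonic by Lemma \ref{weight}. It is $O(|X|^{3/2})$ at the origin and $O(|X|^{5/2})$ at infinity, so $U\in\cP_2$ by Lemma \ref{expand}. The correspondingly normalized $c^i(t_i)$ then converge to $U$ as well. The family $\{w_{1,\tau}\}$ is compact in $L^1(K_0\cap B_1)$. As the sequence was arbitrary, we conclude that for each $P\in\cP_2$
\begin{equation}\label{close}
\|v_t-c(t)\|+\Bigl|\int_{K_0}\langle\nabla(v_t-c(t)),\nabla(P\chi)\rangle\,w_{1,\delta t}\,dX\Bigr|\le o(1)\,\|v_t\|.
\end{equation}
Here and below $o(1)\to0$ as $\delta\to0$, uniformly in $v$ and $t$.

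A change of variables gives
$$
(c(t),P)=e^{-(D+4)t}\int_{K_0}vP\,\kappa(e^{-t}|X|)\,w_0\,dX .
$$
By (\ref{radial}), $L(P\chi)=-P\bigl(r\kappa'+(D+4)\kappa\bigr)$. Differentiating in $t$, integrating by parts and using the equation for $v_t$, we obtain
$$
(c'(t),P)=\int_{K_0}v_t\,L(P\chi)\,w_0\,dX=\int_{K_0}\langle\nabla v_t,\nabla(P\chi)\rangle\,(f_t-w_0)\,dX .
$$
On $K_0\cap B_1$ we have $|\nabla v_t|\le C_0\|v_t\|$. Thus Lemma \ref{weight}, (\ref{close}) and (\ref{defB}) yield
$$
|c'(t)-\delta\,\mathcal B_{\delta t}\,c(t)|\le o(1)\,\delta\,|c(t)| .
$$
In the variable $\tau=\delta t$, this is a small perturbation of the system of Proposition \ref{cycle} on the fixed interval $[0,T]$. Gronwall's inequality gives $|c(T/\delta)|\le2\eta|c(0)|$ for small $\delta$. By (\ref{close}),
$$
\|v_{T/\delta}\|\le2C_1|c(T/\delta)|\le4C_1\eta|c(0)|\le8C_1^2\eta\|v_0\|=\tfrac14\|v_0\|,
$$
which is the assertion.
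\end{proof}

\section{The proof of Theorem \ref{main}}

Write the points of $\R^{n+1}=\R^m\times\R^2$ as $(X,Y)$, and let $S^1$ act by rotating $Y$. The set
$$
\Omega_0=\{(X,Y):\ X\in K,\ |Y|\le f(X)\}
$$
is closed, convex, unbounded and $S^1$-invariant, and it contains no line. Let $G$ be the convolution of $\dist(\cdot,\Omega_0)$ with the standard Gaussian. Then $G$ is smooth, convex and invariant, and
$$
|G-\dist(\cdot,\Omega_0)|\le c_n:=\sqrt{n+1}.
$$
The Hessian of $G$ is positive definite. Indeed, if $\partial_e^2G$ vanished at some point for a unit vector $e$, then the nonnegative measure $\partial_e^2\dist(\cdot,\Omega_0)$ would vanish. The distance would then be affine and nonnegative, hence constant, on lines parallel to $e$, and $\Omega_0$ would contain a line.

Set $\Omega=\{G\le2c_n\}$ and $M=M_\delta=\partial\Omega$. Since $2c_n>\inf G$, this is a smooth complete hypersurface with positive definite second fundamental form. Moreover
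\begin{equation}\label{near}
\Omega_0\subset\Omega\subset\{\dist(\cdot,\Omega_0)\le3c_n\}.
\end{equation}
Thus $\Omega$ is unbounded and contains no line, so $M$ is connected and noncompact. We shall show that $M$ has the required property when $\delta$ is small.

Let $M(R)=M\cap\{|X|<R\}$. By (\ref{between}) and (\ref{near}), for $R\ge1$ we have $|Y|\le C\sqrt R$ on $\Omega\cap\{|X|\le R\}$. In this section the constants $C$ do not depend on $\delta$. We consider sequences $(\delta_i,R_i)$ with $R_i\to\infty$ of two kinds, and attach to each a weighted cone $(K_\infty,w)$:
\begin{itemize}
\item[(I)] $\delta_i\to0$, and $(K_\infty,w)=(K_0,w_0)$;
\item[(II)] $\delta_i=\delta$ is fixed, each $R_i$ is an integer power of $\Lambda$, and $(K_\infty,w)=(K,f)$.
\end{itemize}
Write $M_i=M_{\delta_i}$ and $X_i=X/R_i$. Let $\nu_i$ be the push-forward under $X_i$ of the volume measure of $M_i$, divided by $2\pi R_i^{m+1/2}$.

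\begin{lemma}\label{geometry}
{\rm(a)} For $R\ge1$, any $p,p'\in M(R)$ are joined in $M(R+C\sqrt R)$ by a path of length at most $|X(p)-X(p')|+C\sqrt R$.

{\rm(b)} Take a sequence of either kind and a compact subset $E$ of the interior of $K_\infty$. For large $i$, the part of $M_i$ over $R_iE$ has the form $|Y|=g_i(X)$, where $R_i^{-1/2}g_i(R_i\,\cdot)\to w$ and $(\nabla g_i)(R_i\,\cdot)\to0$ uniformly on $E$. Furthermore $\nu_i\to w\,1_{K_\infty}dX$ weakly on $\R^m$.
\end{lemma}

\begin{proof}
(a) Starting at $p$, move $Y$ radially outwards to $|Y|=C\sqrt R$ with $C$ large. Then translate $X$ to $X(p')$, rotate $Y$, and move radially inwards to $p'$. By convexity and invariance this path avoids the interior of $\Omega$. It stays within $C\sqrt R$ of $\Omega$, because $\Omega$ contains the segment from $(X(p),0)$ to $(X(p'),0)$. Its nearest point projection onto $\Omega$ is the required path.

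(b) Let $g_i(X)$ be the radius of the fiber of $\Omega$ over $X$. Over the $R_i$-dilate of a neighborhood of $E$, both $f$ and $g_i$ are concave, nonnegative and $O(R_i^{1/2})$. Their Lipschitz constants near $R_iE$ are therefore $O(R_i^{-1/2})$. By (\ref{near}), $g_i-f=O(1)$ on $R_iE$. The convergence of $g_i$ now follows from Lemma \ref{weight} in case (I), and from periodicity in case (II). The metric over $R_iE$ is
\begin{equation}\label{metric}
|dX|^2+dg_i^2+g_i^2d\vartheta^2,
\end{equation}
where $\vartheta$ is the argument of $Y$. Hence $\nu_i\to w\,dX$ in the interior of $K_\infty$.

It remains to exclude concentration at $\partial K_\infty$. Take a cube of side $\epsilon$ in a fixed ball. The part of $M_i$ over its $R_i$-dilate lies on the boundary of a convex subset of the product of that dilate with a disc of radius $C\sqrt{R_i}$. Surface area is monotone under inclusion of convex bodies, so the cube has $\nu_i$-measure at most $C(\epsilon^m+\epsilon^{m-1}R_i^{-1/2})$. Thus every weak limit of the $\nu_i$ is absolutely continuous. It is supported in $K_\infty$ by (\ref{near}), and the claim follows.
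\end{proof}

For a function $u$, let $S_u(R)=\sup_{M(R)}|u|$, and let $I_u(R)^2$ be the average of $u^2$ over $M(R)$. We use two classical facts about a harmonic function on a ball $B_p(r)$ in a complete manifold of nonnegative Ricci curvature. By \cite{CY}, $|\nabla u|(p)\le C(n)r^{-1}\sup_{B_p(r)}|u|$. By \cite{LS}, $u^2(p)$ is at most $C(n)$ times the average of $u^2$ over $B_p(r)$.

The map $X$ is $1$-Lipschitz on $M$, and $M(R)$ has diameter at most $CR$ for $R\ge1$. With volume comparison we get, for $R\ge1$, $\rho>1$ and $u$ harmonic on $M(\rho R)$,
\begin{equation}\label{elliptic}
R\sup_{M(R)}|\nabla u|\le C(n,\rho)\,S_u(\rho R),\qquad S_u(R)\le C(n,\rho)\,I_u(\rho R).
\end{equation}

\begin{lemma}\label{compact}
Take a sequence of either kind and $0<\rho\le\infty$. Let $u_i$ be $S^1$-invariant harmonic functions on $M_i(\rho R_i)$ such that $S_{u_i}(rR_i)$ is bounded for each $r<\rho$. Then a subsequence converges to a $w$-harmonic function $v$ on $K_\infty\cap B_\rho$, in the sense that $u_i(p_i)\to v(Z)$ whenever $X_i(p_i)\to Z\in B_\rho$.

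For $r<\rho$, the quantities $S_{u_i}(rR_i)$ and $I_{u_i}(rR_i)^2$ tend to the supremum of $|v|$ and the $w$-average of $v^2$ on $K_\infty\cap B_r$, respectively. For $2r<\rho$,
$$
\Lip(v|_{K_\infty\cap B_r})\le Cr^{-1}\sup_{K_\infty\cap B_{2r}}|v| .
$$
\end{lemma}

\begin{proof}
Let $r<r'<\rho$. By (\ref{elliptic}) and Lemma \ref{geometry}(a), for $p,p'\in M_i(rR_i)$,
$$
|u_i(p)-u_i(p')|\le C(n,r'/r)\,r^{-1}S_{u_i}(r'R_i)\bigl(|X_i(p)-X_i(p')|+o(1)\bigr).
$$
The Arzel\`a--Ascoli argument gives $v$, the convergence of the suprema and the Lipschitz bound. The averages converge because the $\nu_i$ do.

For $\varphi\in C_c^\infty(B_\rho)$, multiply the identity $\int_{M_i}\langle\nabla u_i,\nabla(\varphi\circ X_i)\rangle=0$ by $R_i^2/(2\pi R_i^{m+1/2})$. Over a compact subset $E$ of the interior of $K_\infty$, regard $u_i$ as a function of $X_i$. On the support of $\varphi$ its gradient converges weak-$*$ to $\nabla v$. By (\ref{metric}), this part of the integral tends to $\int_E\langle\nabla v,\nabla\varphi\rangle w\,dX$. The remaining part is bounded by a constant times $\nu_i(\operatorname{supp}\varphi\setminus E)$, whose upper limit tends to zero as $E$ exhausts the interior. This proves (\ref{weak}).
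\end{proof}

The next two lemmas follow the scheme of \cite{Di} and \cite{X}.

\begin{lemma}\label{circles}
Let $\lambda\in\{\frac32,\frac52\}$. There are $\delta_0,R_0>0$ such that, for $\delta\le\delta_0$ and $R\ge R_0$, every $S^1$-invariant harmonic function $u$ on $M(2R)$ satisfies
$$
I_u(2R)\le2^\lambda I_u(R)\quad\Longrightarrow\quad I_u(R)\le2^\lambda I_u(R/2).
$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_i$ along a sequence of kind (I). Normalize them by $I_{u_i}(R_i)=1$. By (\ref{elliptic}) and Lemma \ref{compact}, a subsequence converges on $K_0\cap B_2$. The coefficients $a_j$ of the limit in Lemma \ref{expand} satisfy
$$
\sum a_j=1,\qquad\sum a_j4^{j}\le4^\lambda,\qquad\sum a_j4^{-j}\le4^{-\lambda}.
$$
For the second inequality we apply the convergence on $B_r$ and let $r\uparrow2$. It follows that $\sum a_j(4^{j-\lambda}+4^{\lambda-j})\le2$. This is impossible, because $\lambda$ is not an integer.
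\end{proof}

\begin{lemma}\label{exist}
After decreasing $\delta_0$, for each $\delta\le\delta_0$ there is a space $\mathcal V$ of $S^1$-invariant harmonic functions on $M$, of dimension $\binom{n-1}2+1$, such that
\begin{equation}\label{upper}
I_u(2^{j+1}R_0)\le2^{5/2}I_u(2^jR_0)\qquad\text{for all }u\in\mathcal V,\ j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For $P\in\cP_0\oplus\cP_1\oplus\cP_2$, let $u_{P,R}$ be the harmonic function on $M(4R)$ with $u_{P,R}-P(X/R)\in H^1_0(M(4R))$. It is invariant by uniqueness, and bounded by $\sup_{B_4}|P|$ by the maximum principle.

We claim that $u_{P,R_i}\to P$ along every sequence of kind (I). Extend $\psi_i=u_{P,R_i}-P\circ X_i$ by zero. Then
\begin{equation}\label{energy}
\int_{M_i}|\nabla\psi_i|^2=-\int_{M_i}\langle\nabla(P\circ X_i),\nabla\psi_i\rangle .
\end{equation}
With the normalization used in Lemma \ref{compact}, these energies are bounded. By (\ref{metric}), a subsequence of the $\psi_i$ converges weakly in $H^1_{\rm loc}$ of the interior of $K_0$. The limit $\psi$ is bounded, vanishes for $|X|>4$, and has $\int|\nabla\psi|^2w_0<\infty$.

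The normalized right hand side of (\ref{energy}) tends to $-\int\langle\nabla P,\nabla\psi\rangle w_0$. Here the contribution from near $\partial K_0$ is small by the Cauchy--Schwarz inequality and the convergence of $\nu_i$. This limit is zero: since $LP=0$, integration by parts over $\{x,y>\epsilon\}$ leaves only a boundary term of size $O(\epsilon)$. By lower semicontinuity $\nabla\psi=0$, so $\psi=0$. Together with Lemma \ref{compact} this proves the claim.

For a nonzero $P$ of degree at most two, the ratio of the limiting $L^2$ averages on $B_2$ and $B_1$ is at most $4$. The map $P\mapsto u_{P,R}$ is linear on a finite-dimensional space. Hence, for all small $\delta$, all large $R$ and all $P\ne0$,
$$
0<I_{u_{P,R}}(2R)\le2^{5/2}I_{u_{P,R}}(R).
$$
Take $R=2^lR_0$. By Lemma \ref{circles}, the functions $u_{P,R}$ satisfy the inequality in (\ref{upper}) for $0\le j\le l$. In particular $I_u(R_0)$ is a Euclidean norm on this space of functions, whose dimension is given by (\ref{count}). Choose an orthonormal basis and let $l\to\infty$. By (\ref{elliptic}), a subsequence of these bases converges locally uniformly on $M$ to an orthonormal family of harmonic functions. Its span satisfies (\ref{upper}).
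\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that for small $\delta$ every $u\in\mathcal V$ has growth order at most
$$
d=\max\Bigl\{\frac32,\ 2-\frac{\delta\log2}{T}\Bigr\}<2 .
$$
Since $X$ is $1$-Lipschitz on $M$, it suffices to prove that $S_u(R)=O(R^d)$.

Suppose first that $I_u(2^{j+1}R_0)\le2^{3/2}I_u(2^jR_0)$ for infinitely many $j$. By Lemma \ref{circles} this holds for all $j\ge0$, and (\ref{elliptic}) gives $S_u(R)=O(R^{3/2})$.

Otherwise, by (\ref{upper}), the ratio $I_u(2^{j+1}R_0)/I_u(2^jR_0)$ lies in $[2^{3/2},2^{5/2}]$ for all large $j$. For $2^jR_0\le R\le2^{j+1}R_0$ we have
$$
I_u(2^jR_0)\le S_u(R)\le CI_u(2^{j+2}R_0).
$$
Hence, for all large $R$ and all $\rho\ge1$,
\begin{equation}\label{twoside}
C^{-1}\rho^{3/2}\le\frac{S_u(\rho R)}{S_u(R)}\le C\rho^{5/2},
\end{equation}
with $C$ independent of $u$ and $\delta$.

Let $R_i\to\infty$ be integer powers of $\Lambda$. By (\ref{twoside}) and Lemma \ref{compact}, a subsequence of $u/S_u(R_i)$ converges to an $f$-harmonic function on $K$. The limit satisfies (\ref{window}) with a constant $C_0$ independent of $u$ and $\delta$. Now fix $\delta\le\delta_0$ so small that Proposition \ref{decay} applies with this $C_0$. As the sequence $R_i$ was arbitrary,
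$$
\limsup_{j\to\infty}\frac{S_u(\Lambda^{j+1})}{S_u(\Lambda^j)}\le\frac{\Lambda^2}4 .
$$
Thus $S_u(\Lambda^j)=O\bigl((\Lambda^2/2)^j\bigr)$. Since $S_u$ is nondecreasing and $\log\Lambda=T/\delta$, this gives $S_u(R)=O(R^d)$.

We conclude that $h_d(M)\ge\dim\mathcal V=\binom{n-1}2+1$, which exceeds $n+1$ when $n\ge5$.
\end{proof}

\section{Higher degrees}

We finish by proving Corollary \ref{cor}. Let $M^5$ and $d\in(1,2)$ be given by Theorem \ref{main}, so that $h_d(M)\ge7$. The product $M\times\R^p$ has nonnegative curvature operator. Put $d'=d+\ell-2\in(\ell-1,\ell)$ and $H_j(p)=h_j(\R^p)$. For a fixed integer $j\ge0$, the function $H_j$ is a polynomial in $p$ with leading term $p^j/j!$.

Multiply the harmonic functions of growth order at most $d$ on $M$ by the harmonic polynomials of degree at most $\ell-2$ on $\R^p$. Adjoin the homogeneous harmonic polynomials of degree $\ell-1$ on $\R^p$. All these functions are harmonic on the product and have growth order at most $d'$. Therefore
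$$
h_{d'}(M\times\R^p)\ge H_{\ell-1}(p)+6H_{\ell-2}(p)=H_{\ell-1}(p)+(6+o(1))\frac{p^{\ell-2}}{(\ell-2)!}
$$
as $p\to\infty$. On the other hand,
$$
h_{d'}(\R^{p+5})=H_{\ell-1}(p+5)=H_{\ell-1}(p)+(5+o(1))\frac{p^{\ell-2}}{(\ell-2)!}.
$$
The first quantity is larger for all sufficiently large $p$. \qed

\end{document}
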